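\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Sg}[1]{\mathfrak{H}_{#1}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title[Hodge classes on Siegel modular varieties]
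{Hodge classes on Siegel modular varieties, quaternion algebras and theta lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g\ge5$. For every congruence subgroup of $\Sp_{2g}(\Q)$ we find all Hodge
classes of codimension $g-1$ on the Siegel modular variety. Modulo tautological
classes they form a direct sum indexed by the indefinite quaternion algebras
over $\Q$, and the special subvarieties span exactly the summand of the split
algebra. Hence Noether--Lefschetz cycles and tautological classes generate on
the moduli space of abelian varieties of any polarization type, while with full
level $N$ they generate if and only if $N$ is a prime power. Whenever they
generate, we prove the Hodge and Tate conjectures in all codimensions below
$\min(2g-5,\,g(g+2)/8)$. The tools are: (1) the theory of singular automorphic
forms of Howe and Li; (2) the Kudla--Millson form on $\Sg{1}\times\Sg{g}$;
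(3) a computation with joint harmonics in the oscillator representation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Gamma\subset\Sp_{2g}(\Q)$ be a congruence subgroup and
$X_\Gamma=\Gamma\backslash\Sg{g}$. A basic question is whether the Hodge classes
of $X_\Gamma$ come from its special subvarieties. For divisors in genus two the
answer is yes at every level. Weissauer \cite{We1,We2} showed that $\HH^2$ is
pure and that $\HH^{1,1}$ is spanned by divisor classes, and He and Hoffman
\cite{HH} showed that Humbert surfaces suffice. Since $\Sp_4$ is isogenous to
$\SO(3,2)$, their theorem belongs to two series. In the orthogonal series it was
extended by Bergeron, Li, Millson and M{\oe}glin \cite{BMM1,BLMM}, who proved in
particular the Noether--Lefschetz conjecture for K3 surfaces of every degree.
This paper treats the symplectic series.

\subsection{}
For $g\ge3$ the largest proper special subvarieties are the loci of abelian
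varieties containing an elliptic curve. They have codimension $g-1$. We call
these Noether--Lefschetz loci \emph{elliptic cycles}. Greer and Lian \cite{GL}
related them to Kudla--Millson theory for $\OO(2g,2g)$. Their cohomology classes
are the coefficients of a modular form of weight $2g$, by work of Garc\'ia, Greer
and Iribar L\'opez \cite{GGI}, of Yao \cite{Ya}, who allows level structure, and
of Cheek, Tamura and Xia (see \cite{GGI}).

Generation has been studied for $\Gamma=\Sp_{2g}(\Z)$, where the pure cohomology
in low degree is controlled by \cite[Appendix]{HT} and \cite{CPT}. It is
conjectured in \cite{GGI} that elliptic cycles and tautological classes span the
pure part of $\HH^{2g-2}$ in that case. This is verified there for $g\le7$, for
$g=12$, and for even $g$ from $16$ to $6000$.

\subsection{}
We settle the generation problem for Hodge classes for all congruence subgroups
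and all $g\ge5$. Put
\[
c_g=\min\bigl(2g-5,\ g(g+2)/8\bigr).
\]
Then $c_g>g-1$, and $c_g=2g-5$ for $g\ge10$. Theorem \ref{T:main} gives the
following.
\begin{enumerate}
\item[A.] \emph{The analogue of Weissauer's theorem holds at every level.} The
group $\HH^{2g-2}(X_\Gamma)$ is pure, and $\HH^{g-1,g-1}$ is spanned by Hodge
classes. It is the direct sum of the tautological classes and of one space
$\bH_B^\Gamma$ for each indefinite quaternion algebra $B$ over $\Q$. Modulo
tautological classes, the special subvarieties span exactly the summand with
$B=\mr M_2(\Q)$.
\item[B.] \emph{The analogue of the Noether--Lefschetz conjecture holds for every
polarization type.} On the moduli space of polarized abelian varieties of any
type, with any level structure at one prime, all Hodge and Tate classes of
codimension $<c_g$ are polynomials in tautological classes and elliptic cycles.
\item[C.] \emph{The analogue of the He--Hoffman theorem fails in general.} For the
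principal congruence subgroup $\Gamma(N)$, special subvarieties and tautological
classes span the Hodge classes of codimension $g-1$ if and only if $N$ has at
most one prime factor.
\end{enumerate}
The simplest case of B is the generation of Hodge classes predicted in
\cite{GGI}. The dichotomy in C is Hilbert reciprocity: an indefinite quaternion
division algebra ramifies at two primes at least.

We do not prove that the classes in $\bH_B^\Gamma$ are algebraic when $B$ is a
division algebra. Special cycles also miss some divisor classes on ball
quotients (see \cite{BMM2}), but there the Lefschetz $(1,1)$ theorem supplies the
missing cycles.

The plan of the proof comes from \cite{HH}, and has three steps.
\begin{enumerate}
\item[1.] The theorems of Howe and Li show that the relevant automorphic forms are
theta lifts from quadratic spaces of signature $(2,2)$. These spaces turn out to
be the norm forms of quaternion algebras.
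\item[2.] A $p$-adic invariant shows that elliptic cycles have no component at a
division algebra. At the split algebra, the lifts made with the Kudla--Millson
form lie in the span of elliptic cycles. The kernel used here is that of
\cite{GL,GGI}.
\item[3.] Howe's theory of harmonics shows that these particular lifts exhaust the
split summand.
\end{enumerate}

\subsection{}
Sections \ref{S:siegel} through \ref{S:fock} describe the cohomology, and the main
theorem is in section \ref{S:main}. Sections \ref{S:special} and \ref{S:theta}
prove the facts about cycles used there. Sections \ref{S:iso} through
\ref{S:cohrep} contain auxiliary results whose proofs do not depend on the rest
of the paper. Throughout, $g\ge5$. We write $\A=\R\times\A_f$ for the adeles,
$[H]=H(\Q)\backslash H(\A)$, and $\psi$ for the standard character of $\A/\Q$.

\section{Siegel modular varieties}\label{S:siegel}

\subsection{}
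Let $W=\Q^{2g}$ with its symplectic form $\langle\ ,\ \rangle$, and let $G=\Sp(W)$.
We regard $\Sg{g}$ as the space of positive complex structures on $W_\R$. Let
$K=\mr U(g)$, and let $\mfr g=\mfr k\oplus\mfr p$ be the complexified Cartan
decomposition. A congruence subgroup $\Gamma$ is the intersection of $G(\Q)$ with
a compact open subgroup of $G(\A_f)$. By strong approximation, that subgroup is
the closure $\overline\Gamma$. The limit
\[
\bH^k=\varinjlim_\Gamma\HH^k(X_\Gamma,\Q)
\]
is a smooth $G(\A_f)$-module, with $\Gamma$-invariants $\HH^k(X_\Gamma,\Q)$. For
neat $\Gamma$ the variety $X_\Gamma$ is smooth. Statements about cycle classes pass
from a neat normal subgroup to any $\Gamma$ by averaging.

\subsection{}
The space of Hodge classes is
$\Hdg^c(X_\Gamma)=\HH^{2c}(X_\Gamma,\Q)\cap W_{2c}\cap F^c$. For neat $\Gamma$ it
consists of the restrictions of Hodge classes on a smooth compactification. Let
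$R^c\subset\Hdg^c(X_\Gamma)$ be the space of tautological classes, that is, of
polynomials in the Chern classes $\lambda_i$ of the Hodge bundle. We put $R^c=0$
for $c<0$.

For a nondegenerate plane $P\subset W$, let $D_P\cong\Sg{1}\times\Sg{g-1}$ be the
set of complex structures that preserve $P_\R$. Its image in $X_\Gamma$ is an
elliptic cycle. Let $\bZ\subset\bH^{2g-2}$ be the span of the classes of elliptic
cycles at all levels. Then $\bZ^\Gamma$ is the span of the elliptic cycles of
$X_\Gamma$.

\section{Cohomology and automorphic forms}\label{S:cohauto}

\subsection{}
For an irreducible unitary representation $\pi$ of an adelic group, let $m(\pi)$ be
the dimension of the space of homomorphisms from $\pi$ to the automorphic forms.
Let $m_{\mr{disc}}(\pi)\le m(\pi)$ be its multiplicity in the discrete spectrum. By
\cite{BC}, the $L^2$-cohomology of the tower is the source of the natural map
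\begin{equation}\label{E:L2}
\bigoplus_\pi m_{\mr{disc}}(\pi)\,\HH^k(\mfr g,K;\pi_\infty)\otimes\pi_f
\longrightarrow\bH^k\otimes\C .
\end{equation}
At each level, $L^2$-cohomology is the intersection cohomology of the Satake
compactification $X_\Gamma^*$ \cite{Lo,SS}. The map \eqref{E:L2} has image $W_k$
and respects Hodge types \cite[Theorem 5.4]{HZ}. It is linear over the ring
$\HH^*(\mfr g,K;\C)$ of invariant forms, whose image is $R^*\otimes\C$.

\begin{thm}\label{T:pure}
The map \eqref{E:L2} is an isomorphism for $k\le2g-2$.
\end{thm}

\begin{proof}
It suffices to treat $X=X_{\Gamma(N)}$ with $N\ge3$. The boundary strata of genus
$\le g-2$ have codimension $\ge2g-1$. By the cosupport condition, removing them
from $X^*$ does not change $\mr{IH}^k$ for $k\le2g-2$. Let $j$ be the inclusion of
$X$ into what remains. The remaining strata have codimension $g$, so the
intersection complex is $\tau_{\le g-1}Rj_*\Q$.

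Each remaining stratum is $\Gamma'\backslash\Sg{g-1}$ with $\Gamma'$ of finite index
in $\Sp_{2g-2}(\Z)$. Its link is a Heisenberg nilmanifold of dimension $2g-1$. For
$g\le b\le2g-1$, the local system $R^bj_*\Q$ is therefore the primitive part of
$\bigwedge^{2g-1-b}\Q^{2g-2}$. This representation is irreducible and nontrivial
if $b\le2g-2$. By Borel's vanishing theorem, in the form \cite[Theorem 2]{Ts},
$\HH^a(\Gamma',\cdot)$ vanishes on such representations for $a\le g-2$. Hence
$\tau_{\ge g}Rj_*\Q$ has no hypercohomology in degrees $\le2g-2$.
\end{proof}

\subsection{}
By section \ref{S:cohrep}, only three nontrivial unitary representations of $G(\R)$
matter to us. The first, called $A$, has cohomology of types $(c,c)$ with
$c\ge g-1$, and $\dim\HH^{g-1,g-1}(\mfr g,K;A)=1$. The other two, $A^\pm$, have
cohomology of types $(g+j,j)$ and $(j,g+j)$.

\section{The theorems of Howe and Li}\label{S:li}

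For a nondegenerate quadratic space $(V,Q)$ of even dimension, let $\omega$ be the
oscillator representation of $\OO(V)\times G$ on the Schwartz space $\mc S(V^g)$.
At the real place we use Harish-Chandra modules. For an irreducible
representation $\sigma$ of $\OO(V)$ over a local field, put
\[
\theta(\sigma)=(\omega\otimes\sigma^\vee)_{\OO(V)} .
\]
For an adelic representation put $\theta(\sigma)=\bigotimes'_{p\le\infty}\theta(\sigma_p)$.

\begin{thm}\label{T:li}
Consider quadratic spaces $V$ of even dimension $<g$, and irreducible unitary
representations $\sigma$ of their orthogonal groups.
\begin{enumerate}
\item[1.] Over $\R$ or $\Q_p$, the representation $\theta(\sigma)$ is nonzero,
irreducible and unitary, and it determines the pair $(V,\sigma)$.
\item[2.] Let $\pi$ occur in the discrete spectrum of $G$, and suppose
$\pi_\infty=\theta(\sigma_\infty)$ for a real pair $(V_\infty,\sigma_\infty)$. Then
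$\pi=\theta(\sigma)$ for a space $V$ over $\Q$ and a representation $\sigma$ of
$\OO(V)(\A)$ with these real components.
\item[3.] Over $\Q$ one has
$m_{\mr{disc}}(\sigma)\le m_{\mr{disc}}(\theta(\sigma))\le m(\theta(\sigma))\le m(\sigma)$.
\end{enumerate}
\end{thm}

For the irreducible quotient of $\theta(\sigma)$, part 1 is due to Li
\cite{Li1,Li2}. That $\theta(\sigma)$ is itself irreducible is
\cite[Theorem A]{LM} over $\R$ and \cite[\S7]{CZ2} over $\Q_p$. Parts 2 and 3 are
due to Howe \cite{Ho1} and Li \cite{Li3}; see also \cite[\S3]{CZ1}.

\subsection{}\label{SS:type}
Let $p$ be finite. We recall how $V$ is recovered from $\theta(\sigma)$. Say that a
symmetric matrix $T$ \emph{occurs} in a smooth representation of $G(\Q_p)$ if there
is a nonzero functional on which the Siegel unipotent radical acts by
$n(b)\mapsto\psi(\mr{tr}\,Tb)$.

The element $n(b)$ multiplies $\Phi\in\mc S(V^g)$ by $\psi(\mr{tr}\,Q(x)b)$, where
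$Q(x)$ is the moment matrix of $x\in V^g$. So only moment matrices occur in a
quotient of $\omega$. If the entries of $x_0\in V^g$ span $V$, its $\OO(V)$-orbit is
closed and free, and
\begin{equation}\label{E:orbit}
\Phi\otimes\xi\longmapsto\int_{\OO(V)}\Phi(h^{-1}x_0)\,\sigma^\vee(h)\xi\,dh
\end{equation}
defines a nonzero map $\theta(\sigma)\to\sigma^\vee$. It shows that $Q(x_0)$ occurs
in $\theta(\sigma)$. Thus $V$ is the nondegenerate part of any $T$ of maximal rank
that occurs. We call $V$ the \emph{type} of $\theta(\sigma)$. The trivial
representation has type $0$.

An automorphism of $\C$ changes $\psi(x)$ into $\psi(ax)$ with $a\in\Z_p^\times$. So
conjugating a representation by it rescales the type.

\section{Adelic formulation}\label{S:adelic}

\subsection{}\label{SS:sigma}
Let $B$ be an indefinite quaternion algebra over $\Q$, possibly split, and let
$V=(B,\Nrd)$. The reduced norm is surjective, both locally and globally. So
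rescaling does not change the isometry class of $V$ or of $V_p$. We have
\[
\SO(V)=\{(b_1,b_2)\in B^\times\times B^\times:\Nrd b_1=\Nrd b_2\}/\mathbb G_m,
\]
acting by $x\mapsto b_1xb_2^{-1}$. The two projections
$\mr{pr}_1,\mr{pr}_2:\SO(V)\to PB^\times$ are surjective on rational and on adelic
points. The main involution lies in $\OO(V)$ and exchanges them.

Let $\tau$ be a cuspidal representation of $PB^\times(\A)$ such that $\tau_\infty$ is
the discrete series of weight $2g$. We view $\tau$ as a representation of
$\SO(V)(\A)$ through $\mr{pr}_1$. Then $\Ind_{\SO(V_p)}^{\OO(V_p)}\tau_p$ is
irreducible unless $\tau_p$ is a character, which can happen only if $B$ ramifies
at $p$. Let $\Sigma(B)$ be the set of all $\sigma=\bigotimes'\sigma_p$, for varying
$\tau$, in which each $\sigma_p$ is a constituent of $\Ind\tau_p$. They all have the
same real component, which from now on we call $\sigma_\infty$.

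\begin{prop}\label{P:dec}
The $(g-1,g-1)$-part of $\bH^{2g-2}\otimes\C$ is the complexification of a rational
subspace
\[
R^{g-1}\oplus\bigoplus_B\bH_B,\qquad
\bH_B\otimes\C\cong\bigoplus_{\sigma\in\Sigma(B)}\theta(\sigma)_f .
\]
\end{prop}

\begin{proof}
Apply theorem \ref{T:pure} and lemma \ref{L:VZ}. If $\pi_\infty$ is trivial then so
is $\pi$, and we get $R^{g-1}\otimes\C$. If $\pi_\infty=A^\pm$, there is no
contribution of type $(g-1,g-1)$, and each $\pi_p$ has a type of dimension two by
proposition \ref{P:A} and theorem \ref{T:li}.

Finally $A=\theta(\sigma_\infty)$, by proposition \ref{P:A}. Theorem \ref{T:li} and
proposition \ref{P:mult} show that the discrete $\pi$ with $\pi_\infty=A$ are exactly
the $\theta(\sigma)$ with $\sigma$ in some $\Sigma(B)$, and that
\begin{equation}\label{E:one}
m_{\mr{disc}}(\theta(\sigma))=m(\theta(\sigma))=1 .
\end{equation}
The contribution of $B$ is thus the sum of those isotypic components of
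$\bH^{2g-2}\otimes\C$ that have type $(B_p,\Nrd)$ at every $p$. By \ref{SS:type} it
is stable under $\mr{Aut}(\C)$, so it is defined over $\Q$.
\end{proof}

The next two lemmas show at which levels a division algebra contributes.

\begin{lem}\label{L:none}
Suppose $B$ ramifies at $p$. If $\overline\Gamma$ contains a maximal compact
subgroup of $\SL(P)$ for some nondegenerate plane $P\subset W\otimes\Q_p$, then
$\bH_B^\Gamma=0$.
\end{lem}

\begin{proof}
It suffices to show that this subgroup fixes no nonzero vector of
$\omega_p=\mc S(V_p)\otimes\mc S(V_p^{g-1})$, where $\SL(P)$ acts on the first factor.
All maximal compact subgroups of $\SL_2(\Q_p)$ are conjugate under
$\mr{GL}_2(\Q_p)$, and such a conjugation only rescales $V_p$. So we may take
$\SL_2(\Z_p)$.

Let $\mc O$ be the maximal order of $B_p$ and $\mfr P$ its maximal ideal. A fixed
function is supported on $\{\Nrd\in\Z_p\}=\mc O$, and so is its Fourier transform.
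It is then invariant under translation by the dual lattice $\mfr P^{-1}$. Since
$\mfr P^{-1}\not\subset\mc O$, it is zero.
\end{proof}

\begin{lem}\label{L:some}
If $B$ is a division algebra of discriminant $D$, then
\[
\dim\bH_B^{\Gamma(D)}\ \ge\ \frac{g-4}{6}\prod_{p\mid D}(p-1)\ >\ 0 .
\]
\end{lem}

\begin{proof}
Let $\mc O\subset B$ be a maximal order. We first count the $\tau$ that have an
$\widehat{\mc O}^\times$-fixed vector. Their number is the dimension of the space of
holomorphic forms of weight $k=2g$ for the group $\mc O^1$. Put
$d=\prod_{p\mid D}(p-1)$. By Riemann--Roch on the Shimura curve, this dimension is
\[
\frac{(k-1)d}{12}
+\Bigl(\Bigl\lfloor\frac k4\Bigr\rfloor-\frac{k-1}4\Bigr)e_2
+\Bigl(\Bigl\lfloor\frac k3\Bigr\rfloor-\frac{k-1}3\Bigr)e_3,
\]
where $e_2=\prod_{p\mid D}(1-(\frac{-4}p))$ and $e_3=\prod_{p\mid D}(1-(\frac{-3}p))$.
As $D$ has an odd prime factor, $e_2$ and $e_3$ are at most $d$. The two
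coefficients are at least $-1/4$ and $-1/3$. So the dimension is at least
$(k-8)d/12$.

For each such $\tau$ we choose $\sigma$ so that $\theta(\sigma)_f$ has a
$\Gamma(D)$-fixed vector. Fix $p$, let $L=\mc O_p$, and let $C\subset\OO(L)$ be the
subgroup acting trivially on $L^\vee/L$. We claim that $\mr{pr}_1$ maps
$C\cap\SO(V_p)$ into the image of $\mc O_p^\times$. If $p\nmid D$, this follows from
$b_1Lb_2^{-1}=L$. If $p\mid D$ and $\Nrd b_1$ has odd valuation, then $(b_1,b_2)$ acts
Frobenius-semilinearly on the $\mathbb F_{p^2}$-line $L^\vee/L=\mfr P^{-1}/\mc O_p$.
Such an element is not in $C$, which proves the claim.

Consequently some constituent $\sigma_p$ of $\Ind\tau_p$ has a $C$-fixed vector. Let
$\xi\ne0$ be a $C$-fixed vector in $\sigma_p^\vee$. Choose $x_0\in(L^\vee)^g$ whose
entries generate $L^\vee$, and let $\Phi$ be the characteristic function of
$x_0+L^g$. If $p\nmid D$ then $L$ is self-dual, and $\Phi$ is fixed by $G(\Z_p)$. If
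$p\mid D$ then $L$ has level $p$, and $\Phi$ is fixed by the principal congruence
subgroup of level $p$. In both cases $\Phi(h^{-1}x_0)\neq0$ exactly when $h\in C$. So
\eqref{E:orbit} sends $\Phi\otimes\xi$ to $\mr{vol}(C)\,\xi$, and the image of
$\Phi\otimes\xi$ in $\theta(\sigma_p)$ is not zero.
\end{proof}

\section{Structure of the oscillator representation}\label{S:fock}

\subsection{}
Let $V=(\mr M_2(\R),\det)$, which has signature $(2,2)$. Its spin group is
$S_1\times S_2$, where $S_1$ and $S_2$ are copies of $\SL_2$ acting on the left and
on the right. Let $K'=\OO(2)\times\OO(2)$, and let $\mc P$ be the polynomial Fock
model of $\omega$.

The degree of a $K$-type or $K'$-type is the least degree in which it occurs in
$\mc P$. A homogeneous polynomial whose $K$-type and $K'$-type both have the same
degree as the polynomial is a joint harmonic. Let $(n)$ be the two-dimensional
representation of $\OO(2)$ with weights $\pm n$. In the joint harmonics,
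$(n)\otimes(n)$ is paired with the $K$-type $(n,0,\dots,0,-n)$, and both have
degree $2n$ \cite{KV}. We use the following theorem of Howe \cite[\S\S3--4]{Ho2}.

\begin{thm}\label{T:howe}
Let $\nu$ be a $K'$-type of least degree in $\sigma_\infty$. Then $\nu$ is paired with
a unique $K$-type $\mu$ in the joint harmonics. The quotient map
$q:\mc P\to\sigma_\infty\otimes\theta(\sigma_\infty)$ is injective on the space
$\nu\otimes\mu$ of joint harmonics.
\end{thm}

\begin{prop}\label{P:A}
We have $\theta(\sigma_\infty)=A$. The representations $A^\pm$ are theta lifts from
$\OO(2,0)$ and $\OO(0,2)$.
\end{prop}

\begin{proof}
The weights of $\SO(2)\times\SO(2)\subset S_1\times S_2$ in $\sigma_\infty$ are
$(\pm2n,0)$ and $(0,\pm2n)$ with $n\ge g$, each occurring once. So its $K'$-types
are the $(n)\otimes(n)$ with $n\ge g$. In theorem \ref{T:howe} we therefore have
\[
\nu=(g)\otimes(g),\qquad\mu=(g,0,\dots,0,-g).
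\]
The infinitesimal character of $\sigma_\infty$ is $(g,g-1)$. By \cite{Pr}, that of
$\theta(\sigma_\infty)$ is $(g,g-1,\dots,1)$, as for the trivial representation.
Since $\theta(\sigma_\infty)$ is unitary, its cohomology equals
$\Hom_K(\bigwedge\mfr p,\theta(\sigma_\infty))$ \cite[II.3.1]{BW}. The type $\mu$ occurs
in $\bigwedge^{g-1,g-1}\mfr p$ by \ref{SS:A}. So lemma \ref{L:VZ} gives
$\theta(\sigma_\infty)=A$.

The representations $A^\pm$ are the lowest weight module with $K$-type
$(g+1,1,\dots,1)$ and its dual. These are the lifts of the representation $(g)$ of
the two definite groups $\OO(2)$ \cite{KV}.
\end{proof}

\subsection{}\label{SS:M}
Let $U=\Q^2$ be the standard module of $S_2$, and put
\[
M=U\otimes W\cong\Hom(U,W)=W^2,\qquad Q(x_1,x_2)=\langle x_1,x_2\rangle .
\]
This space has signature $(2g,2g)$. For $V=\mr M_2$, at any place, a partial Fourier
transform realizes $\omega$ on $\mc S(M)$. In this model $S_2\times G$ acts linearly,
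and $S_1$ acts through the dual pair $(S_1,\OO(M))$.

A point of $\Sg{1}\times\Sg{g}$ splits $M_\R$ into a positive space $M_+$ of
complex linear maps and a negative space $M_-$ of antilinear maps. At the base
point choose eigenbases $u,\bar u$ of $U_\C$ and $e_i,\bar e_i$ of $W_\C$, with $K$
acting on the $e_i$ by the standard representation. The complexifications have
bases
\[
M_+:\ z_i=\bar u\otimes e_i,\quad w_i=u\otimes\bar e_i;\qquad
M_-:\ n_i=u\otimes e_i,\quad\bar n_i=\bar u\otimes\bar e_i .
\]
Identify the Lie algebras of $S_2$ and $G$ with $\Sym^2U$ and $\Sym^2W$. The tangent
space of the symmetric space of $\OO(M)$ is $M_+\otimes M_-$. Up to nonzero scalars,
the tangent map from $\Sg{1}\times\Sg{g}$ is
\begin{equation}\label{E:tangent}
\begin{aligned}
u^2&\mapsto\textstyle\sum_kw_k\otimes n_k, &
e_ie_j&\mapsto z_i\otimes n_j+z_j\otimes n_i,\\
\bar u^2&\mapsto\textstyle\sum_kz_k\otimes\bar n_k, &
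\bar e_i\bar e_j&\mapsto w_i\otimes\bar n_j+w_j\otimes\bar n_i .
\end{aligned}
\end{equation}

The pair $(S_1,\OO(M))$ has the same graded Fock model $\mc P$. In it, the
Kudla--Millson form \cite{KM} is, up to a constant, the cochain
\[
\varphi\bigl((a_1\otimes b_1)\wedge\dots\wedge(a_{2g}\otimes b_{2g})\bigr)
=\det(b_1,\dots,b_{2g})\,a_1\cdots a_{2g}\ \in\ \Sym^{2g}M_{+,\C}\subset\mc P .
\]
Its values have weight $2g$ for $\SO(2)\subset S_1$. We define
$\varphi_j\in\Hom_K(\bigwedge^{2g-2+2j}\mfr p,\mc P)$ for $j=0,1$ by
\[
\varphi_0(\xi)=\varphi(u^2\wedge\bar u^2\wedge\xi),\qquad\varphi_1(\xi)=\varphi(\xi).
\]
Their values have weight $(2g,0)$. This weight space of $\sigma_\infty$ is a line, so
$q\circ\varphi_j$ defines a class
\[
\alpha_j\in\Hom_K(\textstyle\bigwedge^{2g-2+2j}\mfr p,A)=\HH^{2g-2+2j}(\mfr g,K;A).
\]

\begin{prop}\label{P:gen}
The classes $\alpha_0,\alpha_1$ generate $\HH^*(\mfr g,K;A)$ over $\HH^*(\mfr g,K;\C)$.
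\end{prop}

\begin{proof}
Let $E=\bigwedge_{j=1}^{g-1}e_1e_j\wedge\bigwedge_{j=2}^{g}\bar e_g\bar e_j$, as in
\ref{SS:A}. By \eqref{E:tangent}, $\varphi_0(E)$ is a product of two determinants of
size $g$, one in the $n_i$ and one in the $\bar n_i$. The rows of the first are
\[
2z_1n_1,\qquad z_jn_1+z_1n_j\quad(2\le j\le g-1),\qquad\textstyle\sum_kw_kn_k .
\]
This matrix is triangular, with determinant $2z_1^{g-1}w_g$. In the same way the
second determinant is $\pm2w_g^{g-1}z_1$. So $\varphi_0(E)$ is a nonzero multiple of
$z_1^gw_g^g$.

This polynomial has degree $2g$. It is a highest weight vector of type $\mu$, and it
has $K'$-type $\nu$ because its weight is $(2g,0)$. It is therefore a joint harmonic,
and $q(z_1^gw_g^g)\ne0$ by theorem \ref{T:howe}. Hence $\alpha_0\neq0$.

Put $\xi_1=e_1e_g\wedge\bar e_1\bar e_g$ and $\xi_2=e_2^2\wedge\bar e_2^2$. In
$\varphi_1(E\wedge\xi_1)$ the last row above is replaced by $z_gn_1+z_1n_g$, and
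similarly in the second determinant. We again get a nonzero multiple of
$z_1^gw_g^g$. In $\varphi_1(E\wedge\xi_2)$ no row involves $n_g$, so the value is zero.

On the other hand, by \ref{SS:A},
\[
(\lambda_1\alpha_0)(E\wedge\xi_2)=\lambda_1(\xi_2)\,\alpha_0(E)\neq0,
\]
since $\lambda_1$ is a K\"ahler form. Thus $\alpha_1$ and $\lambda_1\alpha_0$ are linearly
independent. By \ref{SS:A} the module is generated in degrees $2g-2$ and $2g$, where
it has dimensions one and two.
\end{proof}

\section{Main Theorem}\label{S:main}

\begin{thm}\label{T:main}
Let $g\ge5$, and let $\Gamma\subset\Sp_{2g}(\Q)$ be a congruence subgroup.
\begin{enumerate}
\item[1.] The Hodge structure $\HH^{2g-2}(X_\Gamma,\Q)$ is pure, and its
$(g-1,g-1)$-part is spanned by
\[
\Hdg^{g-1}(X_\Gamma)=R^{g-1}\oplus\bigoplus_B\bH_B^\Gamma .
\]
Here $B$ runs over the indefinite quaternion algebras over $\Q$.
\item[2.] In codimension $g-1$, the ring generated by the tautological classes and the
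classes of all special subvarieties is
\[
R^{g-1}+\bZ^\Gamma=R^{g-1}\oplus\bH_{\mr M_2(\Q)}^\Gamma .
\]
\item[3.] Suppose $\bH_B^\Gamma=0$ for every division algebra $B$. Then for all $c<c_g$,
\[
\Hdg^c(X_\Gamma)=R^c+R^{c-g+1}\cdot\bZ^\Gamma ,
\]
and this space spans the $\ell$-adic Tate classes of codimension $c$ for every $\ell$.
\item[4.] The hypothesis of part 3 holds if, for all primes $p$ with at most one
exception, $\overline\Gamma$ contains a maximal compact subgroup of $\SL(P)$ for some
nondegenerate plane $P\subset W\otimes\Q_p$. In particular it holds for the
stabilizer of any lattice in $W$, and for its congruence subgroups of prime power
level.
\item[5.] For a division algebra $B$ of discriminant $D$, one has
$\bH_B^{\Gamma(N)}\ne0$ if and only if $D\mid N$. So the space in part 2 is all of
$\Hdg^{g-1}(X_{\Gamma(N)})$ if and only if $N$ has at most one prime factor.
\end{enumerate}
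\end{thm}

A Tate class here is an element of $\HH^{2c}(X_{\Gamma,\overline\Q},\Q_\ell(c))$ fixed
by an open subgroup of the Galois group of a number field of definition.

\begin{proof}
Part 1 is theorem \ref{T:pure} together with proposition \ref{P:dec}.

For part 2, proposition \ref{P:subvar} shows that the only proper special
subvarieties of codimension $\le g-1$ are the elliptic cycles. Propositions
\ref{P:obstruction} and \ref{P:span} give
\[
\bH_{\mr M_2(\Q)}\subset\bZ\subset R^{g-1}\oplus\bH_{\mr M_2(\Q)} .
\]
Now take $\Gamma$-invariants.

For part 3, the $(c,c)$-part of $W_{2c}\HH^{2c}(X_\Gamma,\C)$ is the image of the
$(c,c)$-part of $L^2$-cohomology. By lemma \ref{L:VZ}, only the trivial
representation and those $\pi$ with $\pi_\infty=A$ contribute. By the hypothesis, the
latter have $\Gamma$-fixed vectors only if $\pi=\theta(\sigma)$ with
$\sigma\in\Sigma(\mr M_2(\Q))$. By proposition \ref{P:gen}, their contribution is
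generated over $R^*$ by the images of $\alpha_0\otimes\pi_f^\Gamma$ and
$\alpha_1\otimes\pi_f^\Gamma$. By proposition \ref{P:span}, the first image lies in
$\bZ^\Gamma\otimes\C$ and the second is zero. So the whole $(c,c)$-part is spanned by
$R^c+R^{c-g+1}\bZ^\Gamma$, which proves the statement on Hodge classes.

Tate classes have weight $2c$, so they lie in $W_{2c}$. At neat level, $W_{2c}$ is the
cokernel of a Gysin map between smooth projective varieties. By the Hodge--Tate
decomposition \cite{Fa}, the space of Tate classes therefore has dimension at most
$h^{c,c}(W_{2c})$. The same bound holds for invariants under a finite group. We have
just seen that the algebraic classes attain this dimension.

Part 4 follows from lemma \ref{L:none}, because an indefinite division algebra
ramifies at two primes at least. For its last sentence, recall that a lattice in $W$
is an orthogonal sum of lattices of rank two.

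Part 5 follows from lemmas \ref{L:none} and \ref{L:some}, since any product of two
distinct primes is the discriminant of some $B$.
\end{proof}

\section{Special cycles}\label{S:special}

\begin{prop}\label{P:obstruction}
We have $\bZ\subset R^{g-1}\oplus\bH_{\mr M_2(\Q)}$.
\end{prop}

\begin{proof}
The nondegenerate planes of $W$ form the set $G(\Q)/H(\Q)$, where
$H=\SL_2\times\Sp_{2g-2}$. By strong approximation for $G$ and $H$, its
$\Gamma$-orbits correspond to $\overline\Gamma\backslash G(\A_f)/H(\A_f)$. Hence
$\beta\mapsto\sum_P\beta(P)D_P$ induces a surjection
\[
C_c^\infty(G(\A_f)/H(\A_f))\longrightarrow\bZ\otimes\C .
\]
It commutes with $G(\Q)$, and so with $G(\A_f)$.

Now $G/H$ is the quotient by $S_2$ of the closed subvariety $\{Q=1\}$ of $M$.
Restriction to this subvariety, followed by integration over $S_2(\A_f)$, makes
$\bZ\otimes\C$ a quotient of $\mc S(M(\A_f))$. This is the oscillator representation
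of the split quaternary space.

Let $\theta(\sigma)_f$, with $\sigma\in\Sigma(B)$, be a constituent of the semisimple
module $\bZ\otimes\C$. Then each $\theta(\sigma_p)$ is a quotient of $\mc S(M(\Q_p))$.
By \ref{SS:type}, a matrix of rank four with nondegenerate part $(B_p,\Nrd)$ is a
moment matrix for $\mr M_2(\Q_p)$. So $B_p$ is split for every $p$. Cycle classes have
type $(g-1,g-1)$, and proposition \ref{P:dec} finishes the proof.
\end{proof}

\subsection{}\label{SS:thom}
For the opposite inclusion we use the geometry of the Kudla--Millson form. A vector
$x\in M_\R$ gives a section $x_-$ of the bundle $M_-$ on $\Sg{1}\times\Sg{g}$. If
$Q(x)<0$, this section has no zero. If $Q(x)>0$, its zero locus $D_x$ projects
isomorphically onto $D_P$, where $P=x(U)$. The vanishing is transverse, by
\eqref{E:tangent}.

In the model $\mc S(M_\R)$, write the $2g$-form $\varphi(x)$ as
$\varphi^0(x)e^{-2\pi Q(x)}$. Up to a constant, $\varphi^0(x)$ is the pullback by $x_-$
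of the Mathai--Quillen Thom form \cite{Br,Ga}. This has three standard consequences.
\begin{enumerate}
\item[(a)] The form $\varphi^0(x)$ is closed. It is a polynomial in $x_+,x_-$ times
$e^{4\pi Q(x_-)}$.
\item[(b)] For $v>0$ one has $v\partial_v\varphi^0(\sqrt v\,x)=d\chi^0(\sqrt v\,x)$,
where $\chi^0$ is an equivariant form of the same shape.
\item[(c)] If $Q(x)\ne0$, then $\varphi^0(\sqrt v\,x)$ converges as $v\to\infty$ to a
constant times the current of integration over $D_x$.
\end{enumerate}

Let $\phi\in\mc S(M(\A_f))$ be fixed by neat congruence subgroups
$\Delta\subset S_2(\Q)$ and $\Gamma\subset G(\Q)$. Let $Y=\Delta\backslash\Sg{1}$, with
invariant area form $\kappa$, and let $X=X_\Gamma$. Put
\[
\Theta_t(v)=\sum_{x\in M,\ Q(x)=t}\phi(x)\,\varphi^0(\sqrt v\,x).
\]
For $j=0$, the next lemma is part of the computation of Fourier coefficients in
\cite{GGI,Ya}. We include a proof for both values of $j$.

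\begin{lem}\label{L:thom}
Let $j\in\{0,1\}$. Let $\eta$ be a closed form with compact support on $X$, of degree
complementary to $2g-2+2j$. If $j=0$, assume that $\eta$ has integral zero over every
elliptic cycle. Then for all $t\neq0$,
\[
\int_{Y\times X}\eta\wedge\kappa^j\wedge\Theta_t(v)=0 .
\]
\end{lem}

\begin{proof}
By a partition of unity, $\eta$ is the sum of the $\Gamma$-translates of a form $\eta_0$
supported in a compact set $\Omega\subset\Sg{g}$. Vectors with $Q(x)=t$ are injective
maps $U\to W$, so $\Delta$ acts freely on them. The integral unfolds to
\[
\sum_{x\bmod\Delta}\phi(x)\int_{\Sg{1}\times\Omega}
\eta_0\wedge\kappa^j\wedge\varphi^0(\sqrt v\,x).
\]
Fix a Euclidean norm on $M_\R$. For $h\in S_2(\R)$, at points of $\{h\cdot i\}\times\Omega$
we have $-Q(x_-)\ge\epsilon\|xh\|^2-|t|$ for some $\epsilon>0$.

The vectors $x$ lie in a lattice. So $a(x)=\|x_1\wedge x_2\|$ is bounded below, and the
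number of $\Delta$-orbits with $a(x)\le T$ grows polynomially in $T$. For $\delta>0$, the
integral $\int_{S_2(\R)}e^{-\delta\|xh\|^2}dh$ depends only on $a(x)$, and it decreases
exponentially in $a(x)$. By (a), the sum of integrals converges absolutely. The same
holds with $\chi^0$ or $d\chi^0$ in place of $\varphi^0$. By (b) and Stokes' theorem on the
complete manifold $Y\times X$, the integral is independent of $v$.

Let $v\to\infty$. The same estimates show that the pairs $(x,h)$ with
$\epsilon\|xh\|^2\ge2|t|$ contribute nothing in the limit. Modulo $\Delta$, the remaining
pairs involve finitely many $x$ and a bounded set of $h$. By (c), the limit is a finite
linear combination of integrals
\[
\int_{Z_x}\eta\wedge\kappa^j,\qquad Z_x=(\Delta\times\Gamma)_x\backslash D_x .
\]
Each $Z_x$ is finite over an elliptic cycle in $X$. For $j=0$ the integral vanishes by
assumption. For $j=1$ it vanishes because $\kappa$ is exact on the noncompact curve $Y$,
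while $\eta$ is closed with compact support on $Z_x$.
\end{proof}

\section{Theta correspondence}\label{S:theta}

\subsection{}\label{SS:decay}
Let $V=\mr M_2(\Q)$. For $\Phi\in\omega$, let $\theta(h,s;\Phi)$ be the theta kernel on
$[\OO(V)]\times[G]$. We need its behaviour at the cusps of $S_2$.

Exchange the roles of $S_1$ and $S_2$ in the model of \ref{SS:M}, so that $S_1\times G$
acts linearly. Let $h_i\in S_i(\A)$, with $h_2$ of height $y$ in a Siegel set. For every
$n$, the nonzero vectors contribute $O(y^{-n}(\|h_1\|\,\|s\|)^{n'})$ to
$\theta(h_1h_2,s;\Phi)$, with $n'$ depending on $n$. The term of the zero vector does not
depend on $h_1$. So it disappears on integration against a cusp form on $S_1$. It also
vanishes identically if $\Phi$ has nonzero weight for $\SO(2)\subset S_1(\R)$.

Let $\tau$ be as in \ref{SS:sigma}, and let $\sigma\in\Sigma(\mr M_2(\Q))$ be the unique
representation attached to it. For $f\in\tau$ define
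\[
\theta(\Phi,f)(s)=\int_{[\SO(V)]}\theta(h,s;\Phi)\,\overline{f(\mr{pr}_1h)}\,dh .
\]
Here we integrate first along the fibres $[S_1]$ of $\mr{pr}_2$. By the estimate above,
the inner integral decreases rapidly on the base $[\mr{PGL}_2]$, and $\theta(\Phi,f)$ has
moderate growth.

By strong approximation and the spinor norm, $\theta(\Phi,f)$ is a finite linear
combination of integrals
\begin{equation}\label{E:spin}
\int_{[S_2]}\int_{[S_1]}\theta(h_1h_2,s;\Phi')\,\overline{f'(h_1)}\,dh_1\,dh_2 ,
\end{equation}
where $\Phi'$ and $f'$ are translates of $\Phi$ and $f$ under $\SO(V)(\A_f)$.

\begin{lem}\label{L:lift}
The functions $\theta(\Phi,f)$ span the copy of $\theta(\sigma)$ in the discrete spectrum.
\end{lem}

\begin{proof}
We have $\sigma_p=\Ind\tau_p$ at every place. So the lift factors through
\[
(\omega\otimes\bar\tau)_{\SO(V)}=(\omega\otimes\sigma^\vee)_{\OO(V)}=\theta(\sigma),
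\]
which is irreducible. By \eqref{E:one}, it suffices to show that the lift is not zero.

Take $x_0\in V^g$ whose entries span $V$. The tuples with moment matrix $Q(x_0)$ form two
free orbits of $\SO(V)$. Use the model $\mc S(V^g)$, and let $\Phi$ vanish on the second
orbit at one prime. The Fourier coefficient of $\theta(\Phi,f)$ of index $Q(x_0)$, at
$s=1$, is then
\[
\int_{\SO(V)(\A)}\Phi(h^{-1}x_0)\,\overline{f(\mr{pr}_1h)}\,dh .
\]
The orbit is closed and free, so for $f\neq0$ this is nonzero for some Schwartz function
$\Phi$. By density we may take $\Phi_\infty\in\mc P$.
\end{proof}

\begin{prop}\label{P:span}
Let $\sigma\in\Sigma(\mr M_2(\Q))$. The map \eqref{E:L2} sends
$\alpha_0\otimes\theta(\sigma)_f$ into $\bZ\otimes\C$, and it sends
$\alpha_1\otimes\theta(\sigma)_f$ to zero. In particular $\bH_{\mr M_2(\Q)}\subset\bZ$.
\end{prop}

\begin{proof}
By lemma \ref{L:lift} and the definition of $\alpha_j$, the space of harmonic forms
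$\alpha_j\otimes\theta(\sigma)_f$ is spanned by the lifts $\theta(\varphi_j\otimes\phi,f)$.
Here $\phi\in\mc S(M(\A_f))$, and $f\in\tau$ is holomorphic of weight $2g$. By Poincar\'e
duality, it suffices to show that the forms \eqref{E:spin} with
$\Phi'=\varphi_j\otimes\phi$ pair to zero with every $\eta$ as in lemma \ref{L:thom}.

In classical terms, the kernel attached to $\varphi\otimes\phi$ is
\[
\Theta(\zeta)=\sum_t\Theta_t(\mr{Im}\,\zeta)\,e^{2\pi it\zeta},
\]
where $\zeta$ lies in the upper half plane of $S_1$. It transforms with weight $2g$ under
a congruence subgroup. By \ref{SS:decay} it decreases rapidly at the cusps of $Y$, with
polynomial dependence on $h_1$. So we may exchange the two integrals in \eqref{E:spin}.

By the definition of $\varphi_j$, the integral over $[S_2]$ is a constant times the fibre
integral $\int_Y\kappa^j\wedge\Theta(\zeta)$. The pairing with $\eta$ is therefore a
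multiple of the Petersson product of $f'$ with
\[
F(\zeta)=\int_{Y\times X}\eta\wedge\kappa^j\wedge\Theta(\zeta).
\]
By lemma \ref{L:thom}, all Fourier coefficients of $F$ of nonzero index vanish. As a
function on $\SL_2(\R)$, it is thus left invariant under the upper unipotent subgroup and
under a congruence subgroup. These generate $\SL_2(\R)$, so the function is constant. Its
weight is not zero, so $F=0$.

The last assertion follows because $\alpha_0\neq0$.
\end{proof}

\section{The isogeny $\SL_2\times\SL_2\sim\SO(2,2)$}\label{S:iso}

\begin{prop}\label{P:mult}
Let $V$ be a rational quadratic space of signature $(2,2)$. Let $\sigma$ be an irreducible
unitary representation of $\OO(V)(\A)$ with real component $\sigma_\infty$. If
$V\cong(B,\Nrd)$ and $\sigma\in\Sigma(B)$, then $m_{\mr{disc}}(\sigma)=m(\sigma)=1$.
Otherwise $m(\sigma)=0$.
\end{prop}

\begin{proof}
The module $\sigma_\infty$ is the sum of two parts. On one, $S_2(\R)$ acts trivially and
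$S_1(\R)$ acts by discrete series. On the other the roles are reversed.

Suppose $m(\sigma)>0$. If the discriminant of $V$ is not a square, then $\mr{Spin}(V)$ is
the restriction of scalars of a form of $\SL_2$ from a real quadratic field. Apply strong
approximation at either real place of that field. It shows that an automorphic form fixed
by $S_2(\R)$ is fixed by $\mr{Spin}(V)(\A)$, hence by $S_1(\R)$. This is a contradiction.
So $V$ is similar to the norm form of an indefinite quaternion algebra $B$, and therefore
isometric to it. Now $\mr{Spin}(V)=S_1\times S_2$, where $S_i=\SL_1(B)$.

A homomorphism from $\sigma$ to the automorphic forms is determined by restricting the
forms to $\SO(V)(\A)$. The main involution is rational and exchanges the two parts of
$\sigma_\infty$. So the homomorphism is determined by its values on $S_2(\R)$-fixed
vectors. By strong approximation these values are fixed by $S_2(\A)$, so they are
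automorphic forms on $PB^\times$. Hence $m(\sigma)\le m(\tau)$, where $\tau$ is the space of
$S_2(\A)$-coinvariants of $\sigma$.

The restriction of $\sigma_p$ to $\SO(V_p)$ is either irreducible or the sum of two
inequivalent conjugates. Suppose it has a constituent $\tau_p$ trivial on $S_2$. If
$\tau_p$ is a character, it equals its conjugate and is the whole restriction. Otherwise
its conjugate is not trivial on $S_2$. In both cases the coinvariants are $\tau_p$, and
$\sigma_p\subset\Ind\tau_p$.

So $\tau$ is irreducible and unitary, and $\tau_\infty$ is the discrete series of weight
$2g$. Any automorphic realization of $\tau$ is cuspidal. Indeed, for split $B$ the
holomorphic Eisenstein series of weight $2g$ have nonunitary Hecke eigenvalues. Thus
$\sigma\in\Sigma(B)$, and multiplicity one for $PB^\times$ gives $m(\sigma)\le1$.

Conversely, let $\tau$ be as in \ref{SS:sigma}. Its pullbacks by $\mr{pr}_1$ and
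$\mr{pr}_2$ are inequivalent subrepresentations of $L^2([\SO(V)])$, and the main involution
exchanges them. So $L^2([\OO(V)])$ contains $\Ind_{\SO(V)(\A)}^{\OO(V)(\A)}\tau$. This is
the direct sum of the $\sigma\in\Sigma(B)$ attached to $\tau$.
\end{proof}

\section{Symmetric spaces and special subvarieties}\label{S:sym}

A special subvariety of $X_\Gamma$ is the image of a totally geodesic complex submanifold
of $\Sg{g}$ which is an orbit of $H(\R)^0$, for a connected semisimple $\Q$-subgroup
$H\subset G$. This is the only property of special subvarieties that we use. The following
fact is presumably well known.

\begin{prop}\label{P:subvar}
A proper special subvariety of codimension $\le g-1$ is an elliptic cycle.
\end{prop}

\begin{proof}
Its tangent space at a point is a proper subspace $T$ of the space $\Sym^2\C^g$ of
symmetric matrices. It is closed under the product $\{a,b,c\}=a\bar bc+c\bar ba$.

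The cone of matrices of rank $\le1$ has dimension $g$, so it meets $T$ outside $0$. After a
unitary change of basis, $T$ contains $e=e_1e_1^t$. Write $a_y=e_1y^t+ye_1^t$. Decomposing
$T$ under the operator $\{e,e,\cdot\}$ gives
\[
T=\C e\oplus\{a_y:y\in N\}\oplus T_0,
\]
with $N\subset e_1^\perp$ and $T_0\subset\Sym^2(e_1^\perp)$.

We have $\{a_y,e,a_{y'}\}=yy'^t+y'y^t$. So $T$ contains $\Sym^2N'$, where
$N'=\C e_1\oplus N$. In particular $r=\dim N'<g$. For $s\in T_0$ we have
$\{s,a_y,e\}=a_{s\bar y}$, so $s\overline N\subset N$. Since $s$ is symmetric, it is block
diagonal. Hence
\[
T\subset\Sym^2N'\oplus\Sym^2(N'^\perp),
\]
and $T$ has codimension at least $r(g-r)\ge g-1$. Equality must hold. So $r$ is $1$ or
$g-1$, and the submanifold is $D_P$ for a real plane $P$.

The group $H$ stabilizes $D_P$ and is transitive on it, so $H_\R=\SL(P)\times\Sp(P^\perp)$.
The two factors are not isomorphic, so each is defined over $\Q$. Hence $P$ is rational.
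\end{proof}

\section{Cohomological unitary representations}\label{S:cohrep}

\subsection{}
We use the classification of Vogan and Zuckerman \cite{VZ}. A real vector
$x=(x_1\ge\dots\ge x_g)$ defines a $\theta$-stable parabolic $\mfr q=\mfr l\oplus\mfr u$.
Every irreducible unitary representation with nonzero cohomology is one of the
$A_{\mfr q}$. The cohomology of $A_{\mfr q}$ has types $(r^++j,\,r^-+j)$ with $j\ge0$, where
\[
r^\pm=\#\{(i,k):i\le k,\ \pm(x_i+x_k)>0\}.
\]
The representations $A$, $A^+$ and $A^-$ belong to $x=(1,0,\dots,0,-1)$, $(1,0,\dots,0)$
and $(0,\dots,0,-1)$ respectively.

\begin{lem}\label{L:VZ}
Let $\pi$ be a nontrivial irreducible unitary representation of $G(\R)$.
\begin{enumerate}
\item[1.] If $\HH^{c,c}(\mfr g,K;\pi)\neq0$ for some $c<c_g$, then $\pi=A$.
\item[2.] If $\HH^{2g-2}(\mfr g,K;\pi)\neq0$, then $\pi$ is $A$, $A^+$ or $A^-$.
\end{enumerate}
\end{lem}

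\begin{proof}
Let $x$ have $a$ positive and $b$ negative entries. By symmetry assume $a\ge b$. Then
\[
r^+\ge\tfrac12a(a+1)+a(g-a-b),\qquad r^-\ge\tfrac12b(b+1)+b(g-a-b).
\]
If $(a,b)=(1,0)$ we get $A^+$, with $(r^+,r^-)=(g,0)$. If $(a,b)=(1,1)$, then either
$x_1+x_g=0$ and we get $A$, or $\{r^+,r^-\}=\{g,g-1\}$. It remains to exclude $a\ge2$.

For part 1, suppose first that $a\le g/2$. Then $r^+\ge\frac12a(a+1)+a(g-2a)$. This bound
is concave in $a$. It equals $2g-5$ at $a=2$ and $g(g+2)/8$ at $a=g/2$. If $a>g/2$, then
$r^+\ge\frac12a(a+1)>g(g+2)/8$. So $r^+\ge c_g$ in all cases.

For part 2, the case $(a,b)=(2,0)$ has $r^+=2g-1$. Otherwise $s=a+b\ge3$, and
$r^++r^-\ge s^2/4+s/2+s(g-s)$. This bound is concave in $s$. Since $g\ge5$, it exceeds
$2g-2$ both at $s=3$ and at $s=g$.
\end{proof}

\subsection{}\label{SS:A}
For $A$, the Levi subgroup is $L=\mr U(1,1)\times\Sp_{2g-4}(\R)$. The space
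$\mfr u\cap\mfr p$ has a basis consisting of the $e_1e_j$ with $j<g$ and the
$\bar e_g\bar e_j$ with $j>1$. Their exterior product $E\in\bigwedge^{g-1,g-1}\mfr p$ is a
highest weight vector of weight $\mu=(g,0,\dots,0,-g)$.

By \cite{VZ}, $\mu$ occurs once in $A$, and it is the only $K$-type common to $A$ and
$\bigwedge\mfr p$. For a cochain $\alpha$ and $\xi\in\bigwedge(\mfr l\cap\mfr p)$, the value
$\alpha(E\wedge\xi)$ lies in the highest weight line of $\mu$. This evaluation gives an
isomorphism
\[
\HH^{2g-2+*}(\mfr g,K;A)\cong
\Hom_{L\cap K}(\textstyle\bigwedge^*(\mfr l\cap\mfr p),\C)
=\HH^*(\mathbf P^1\times\mr{LG}_{g-2},\C),
\]
where $\mr{LG}_n$ is the Lagrangian Grassmannian of $\C^{2n}$.

An invariant form vanishes on vectors of nonzero $x$-weight. So the ring
$\HH^*(\mfr g,K;\C)=\HH^*(\mr{LG}_g,\C)$ acts on the right side by restriction. Its
restriction to $\mr{LG}_{g-2}$ is surjective, because both cohomology rings are generated
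by the $\lambda_i$. Hence $\HH^*(\mfr g,K;A)$ is generated in degrees $2g-2$ and $2g$. In
these degrees it has dimensions one and two.

\begin{thebibliography}{BMM2}

\bibitem[BLMM]{BLMM} N. Bergeron, Z. Li, J. Millson and C. M{\oe}glin,
\emph{The Noether--Lefschetz conjecture and generalizations},
Invent. Math. \textbf{208} (2017).

\bibitem[BMM1]{BMM1} N. Bergeron, J. Millson and C. M{\oe}glin,
\emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups},
Int. Math. Res. Not. (2017).

\bibitem[BMM2]{BMM2} N. Bergeron, J. Millson and C. M{\oe}glin,
\emph{The Hodge conjecture and arithmetic quotients of complex balls},
Acta Math. \textbf{216} (2016).

\bibitem[BC]{BC} A. Borel and W. Casselman,
\emph{$L^2$-cohomology of locally symmetric manifolds of finite volume},
Duke Math. J. \textbf{50} (1983).

\bibitem[BW]{BW} A. Borel and N. Wallach,
\emph{Continuous cohomology, discrete subgroups, and representations of reductive groups},
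2nd ed., Amer. Math. Soc., 2000.

\bibitem[Br]{Br} R. Branchereau,
\emph{The Kudla--Millson form via the Mathai--Quillen formalism},
Canad. J. Math. \textbf{76} (2024).

\bibitem[CPT]{CPT} S. Canning, D. Petersen and O. Ta\"ibi,
\emph{The low degree cohomology of compactifications of $A_g$}, arXiv:2601.05888.

\bibitem[CZ1]{CZ1} R. Chen and J. Zou,
\emph{Arthur's multiplicity formula for even orthogonal and unitary groups},
arXiv:2103.07956.

\bibitem[CZ2]{CZ2} R. Chen and J. Zou,
\emph{Big Theta equals small theta generically}, arXiv:2309.06343.

\bibitem[Fa]{Fa} G. Faltings, \emph{$p$-adic Hodge theory},
J. Amer. Math. Soc. \textbf{1} (1988).

\bibitem[Ga]{Ga} L. Garc\'ia,
\emph{Superconnections, theta series, and period domains},
Adv. Math. \textbf{329} (2018).

\bibitem[GGI]{GGI} L. Garc\'ia, F. Greer and A. Iribar L\'opez,
\emph{Symplectic Noether--Lefschetz modularity}, arXiv:2611.37860.

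\bibitem[GL]{GL} F. Greer and C. Lian,
\emph{Modularity of $d$-elliptic loci with level structure}, 2025.

\bibitem[HZ]{HZ} M. Harris and S. Zucker,
\emph{Boundary cohomology of Shimura varieties, III},
M\'em. Soc. Math. Fr. \textbf{85} (2001).

\bibitem[HH]{HH} H. He and J. W. Hoffman,
\emph{Picard groups of Siegel modular threefolds and theta lifting}, arXiv:0712.3718.

\bibitem[Ho1]{Ho1} R. Howe, \emph{Automorphic forms of low rank},
in Lecture Notes in Math. \textbf{880}, Springer, 1981.

\bibitem[Ho2]{Ho2} R. Howe, \emph{Transcending classical invariant theory},
J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[HT]{HT} K. Hulek and O. Tommasi,
\emph{The topology of $\mc A_g$ and its compactifications},
with an appendix by O. Ta\"ibi, in Geometry of Moduli, Springer, 2018.

\bibitem[KV]{KV} M. Kashiwara and M. Vergne,
\emph{On the Segal--Shale--Weil representations and harmonic polynomials},
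Invent. Math. \textbf{44} (1978).

\bibitem[KM]{KM} S. Kudla and J. Millson,
\emph{Intersection numbers of cycles on locally symmetric spaces and Fourier
coefficients of holomorphic modular forms in several complex variables},
Publ. Math. IH\'ES \textbf{71} (1990).

\bibitem[Li1]{Li1} J.-S. Li,
\emph{Singular unitary representations of classical groups},
Invent. Math. \textbf{97} (1989).

\bibitem[Li2]{Li2} J.-S. Li,
\emph{On the classification of irreducible low rank unitary representations of
classical groups}, Compositio Math. \textbf{71} (1989).

\bibitem[Li3]{Li3} J.-S. Li,
\emph{Automorphic forms with degenerate Fourier coefficients},
J. Reine Angew. Math. \textbf{486} (1997).

\bibitem[LM]{LM} H. Y. Loke and J.-J. Ma,
\emph{Invariants and $K$-spectrums of local theta lifts},
Compos. Math. \textbf{151} (2015).

\bibitem[Lo]{Lo} E. Looijenga,
\emph{$L^2$-cohomology of locally symmetric varieties},
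Compositio Math. \textbf{67} (1988).

\bibitem[Pr]{Pr} T. Przebinda,
\emph{The duality correspondence of infinitesimal characters},
Colloq. Math. \textbf{70} (1996).

\bibitem[SS]{SS} L. Saper and M. Stern,
\emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. \textbf{132} (1990).

\bibitem[Ts]{Ts} B. Tshishiku,
\emph{Borel's stable range for the cohomology of arithmetic groups}, arXiv:1904.04902.

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman,
\emph{Unitary representations with nonzero cohomology},
Compositio Math. \textbf{53} (1984).

\bibitem[We1]{We1} R. Weissauer,
\emph{Differentialformen zu Untergruppen der Siegelschen Modulgruppe zweiten Grades},
J. Reine Angew. Math. \textbf{391} (1988).

\bibitem[We2]{We2} R. Weissauer,
\emph{The Picard group of Siegel modular threefolds},
J. Reine Angew. Math. \textbf{430} (1992).

\bibitem[Ya]{Ya} H. Yao,
\emph{Cohomological modularity of Noether--Lefschetz cycles on $\mc A_g(N)$},
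arXiv:2611.37619.

\end{thebibliography}

\end{document}
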